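\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}[1]{\mathsf{#1}}

\begin{document}

\title[Undecidability of generalized torsion]{Undecidability of generalized torsion in hyperbolic $3$--manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generalized torsion element is a non-trivial element of a group such that the identity is a non-empty product of its conjugates.
We prove that no algorithm decides whether the fundamental group of a closed hyperbolic $3$--manifold has such an element.
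From a Turing machine we construct a closed hyperbolic $3$--manifold whose group is not bi-orderable, and which has a generalized torsion element exactly when the machine halts.

It follows that the set of closed hyperbolic $3$--manifolds satisfying the Motegi--Teragaito conjecture is undecidable, and that the least order of a generalized torsion element has no computable bound in terms of a triangulation.
\end{abstract}

\maketitle

\section{Introduction}

The fundamental group of a closed hyperbolic $3$--manifold is torsion-free, but it may still have torsion in the following weaker sense.

\begin{definition}
For a subset $S$ of a group $G$, let $S^+$ be the set of non-empty products of conjugates of elements of $S$.
An element $g\ne 1$ is a \emph{generalized torsion element} if $1\in\{g\}^+$.
Its \emph{order} is the least number of conjugates needed.
\end{definition}

A bi-orderable group has no generalized torsion element, and Motegi and Teragaito \cite{MT} conjectured the converse for $3$--manifold groups.
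Such elements have been found in many hyperbolic $3$--manifold groups \cite{MT,NR}, and their orders can be arbitrarily large \cite{IMT2}.
Restrictions on them come from stable commutator length \cite{CH,IMT1} and from Alexander polynomials \cite{Ito}.
Cai and Clay \cite{CC} disproved the conjecture with a toroidal manifold.
The problem behind all this work remains: \emph{which $3$--manifold groups have a generalized torsion element?}

Himeno, Motegi and Teragaito \cite{HMT} solved it for order two.
In a compact orientable irreducible $3$--manifold with torsion-free group, an element of order two comes from a Seifert fibered piece with an exceptional fiber of even index or a non-orientable base.
For closed hyperbolic manifolds, the problem for any given order $n$ has at least an algorithmic answer.
It asks whether one equation and one inequation have a common solution, and Dahmani and Guirardel \cite{DG} decide such systems from a presentation of a hyperbolic group.
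The word, conjugacy and membership problems for $3$--manifold groups are solvable as well; see \cite{AFW2}.

Our main result shows that, once the order is unrestricted, there is no effective classification.

\begin{theorem}\label{main}
There is an algorithm which, given a Turing machine $\mathcal T$, produces a triangulated closed orientable hyperbolic $3$--manifold $M$ for which we have\textup{:}
\begin{enumerate}
\item $\pi_1(M)$ has a generalized torsion element if and only if $\mathcal T$ halts on the blank tape, and
\item $\pi_1(M)$ is not bi-orderable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{undecidable}
No algorithm decides whether the fundamental group of a given closed hyperbolic $3$--manifold has a generalized torsion element.
\end{corollary}

By (2), the Motegi--Teragaito conjecture holds for $M$ exactly when $\mathcal T$ halts.

\begin{corollary}\label{conjecture}
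No algorithm decides whether a given closed hyperbolic $3$--manifold satisfies the Motegi--Teragaito conjecture.
\end{corollary}

In particular the conjecture has closed hyperbolic counterexamples, which answers \cite[Question 1.4]{CC}.
Comparing Corollary~\ref{undecidable} with the case of bounded order, we also obtain:

\begin{corollary}\label{orders}
For every computable function $f\colon\mathbb N\to\mathbb N$ there are an integer $n$ and a closed hyperbolic $3$--manifold $M$, triangulated with $n$ tetrahedra, such that $\pi_1(M)$ has generalized torsion elements and all of them have order greater than $f(n)$.
\end{corollary}

Generalized torsion concerns a single conjugacy class, whereas a computation uses many rules.
The main algebraic step is therefore to compress all the rules into one word.

\begin{theorem}\label{free}
No algorithm decides, given a word $w$ in a free group and a subset $\{p_0,\dots,p_\ell\}$ of the basis, whether $1\in\{w,p_0,\dots,p_\ell\}^+$.
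\end{theorem}

Section~\ref{sec:planar} collects three tools, and Section~\ref{sec:free} proves Theorem~\ref{free}.
In Section~\ref{sec:braid} we build a toroidal manifold in which the $p_i$ become conjugates of one element $m$, and $w$ becomes a product of conjugates of $m$.
In Section~\ref{sec:hyp} we remove a graph from this manifold and take the double, which is $M$.

\begin{remark}
Our manifolds have positive first Betti number.
We do not know whether Corollary~\ref{undecidable} holds for exteriors of knots in $S^3$.
\end{remark}

Throughout, $g^x=x^{-1}gx$.
When a set $S$ has been specified, $x\preceq y$ means $x^{-1}y\in S^+\cup\{1\}$.
This relation is transitive and invariant under multiplication on both sides.

\section{Planar surfaces and bi-orderings}\label{sec:planar}

Let $N=X_1\cup X_2$ be a closed orientable $3$--manifold, where $X_1$ and $X_2$ are compact, connected, and meet in their common boundary.
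We call the components of this boundary \emph{walls}, and assume that they are $\pi_1$-injective on both sides.

Suppose that $g\in\pi_1(X_i)$ is a generalized torsion element of $\pi_1(N)$.
Then a compact connected planar surface $S$ with $\partial S\neq\varnothing$ maps to $N$, with each oriented boundary component going to a loop in $\operatorname{int}X_i$ which represents $g$.
Among all such surfaces and maps transverse to the walls, choose one for which the preimage of the walls has the fewest circles.
We call it a \emph{reduced surface} for $g$.

Each of these circles is essential in its wall.
Otherwise we could keep a side of it which meets $\partial S$, cap this side with a disk, and push the disk off the wall.
The circles cut $S$ into \emph{parts}, none of which is a disk.
Since $S$ is planar, the parts form a tree.

The next lemma is a topological form of the method of compatible normal subsemigroups of Cai and Clay \cite{CC}.

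\begin{lemma}\label{sink}
For $i=1,2$, let $P_i\subset\pi_1(X_i)$ be a conjugation invariant subsemigroup with $1\notin P_i$, and let $g\in P_1\cup P_2$.
Assume that every essential loop in a wall which lies in the normal closure of $g$ in $\pi_1(N)$ can be oriented so as to lie in both $P_1$ and $P_2$.
Then $g$ is not a generalized torsion element of $\pi_1(N)$.
\end{lemma}

\begin{proof}
Otherwise take a reduced surface, and orient its circles as in the assumption.
The orientation of a circle is the boundary orientation of exactly one adjacent part; direct the corresponding edge of the tree toward that part.
A finite tree has a sink.
All oriented boundary components of that part lie in one $P_i$, so $1\in P_i$, a contradiction.
\end{proof}

A subgroup $C$ of a group $A$ is \emph{relatively torsion-free} if $ac_1ac_2\cdots ac_n=1$, with $n\ge1$ and $c_i\in C$, implies $a\in C$.
The following is a consequence of the gap theorem of Chen and Heuer \cite{CH} and \cite[Theorem 2.4]{IMT1}.
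We include the counting argument, which is that of \cite{Chen,CH}.

\begin{lemma}\label{elliptic}
If the group of each wall is relatively torsion-free in $\pi_1(X_1)$ and in $\pi_1(X_2)$, then every generalized torsion element of $\pi_1(N)$ is conjugate into one of these two groups.
\end{lemma}

\begin{proof}
Represent the element by a loop crossing the walls the least number $L$ of times, and suppose $L>0$.
Number the crossings $1,\dots,L$, and give the label $i$ to the segment which starts at crossing $i$.
Take a planar surface whose $n$ boundary components run along this loop.
The preimage of the walls contains $nL/2$ arcs.
Cutting along these arcs, we obtain at least $2-n+nL/2$ disks.

The segments around such a disk cannot all have the same label.
If they did, relative torsion-freeness would allow us to homotope that segment into a wall and reduce $L$.
So the label strictly increases across some arc in the oriented boundary of each disk.

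An arc joins crossings $i$ and $j$ of opposite directions, so $i\ne j$.
Across its two sides the labels change from $i-1$ to $j$ and from $j-1$ to $i$, where $0$ means $L$.
If $i,j\neq1$, exactly one change is an increase.
For the $n$ arcs with an end at crossing $1$, neither is.
Hence there are at most $nL/2-n$ disks, a contradiction.
\end{proof}

Finally we recall the Magnus ordering; see \cite{CR,MKS,PR}.
Let $K$ be a free group and $1\neq x\in K$.
The lowest non-constant homogeneous term of the Magnus expansion of $x$ is a non-zero element $\operatorname{lt}(x)\in H_1(K)^{\otimes d}$, the \emph{leading term}.
It is natural under homomorphisms which are injective on $H_1$.
If $H_1(K)\subset\Z[\Sigma]$ for a totally ordered set $\Sigma$, declare $x>1$ when the lexicographically largest monomial of $\operatorname{lt}(x)$ has positive coefficient.
This is a bi-ordering of $K$, and naturality gives:

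\begin{lemma}\label{magnus}
Let $1\to K\to A\to H\to1$ be exact, with $K$ free.
Assume that $H_1(K)$ embeds equivariantly in $\Z[\Sigma]$, where $\Sigma$ is an $H$--set with an invariant total order.
Then the above ordering of $K$ is invariant under conjugation by $A$.
If $H$ is bi-orderable, then so is $A$. \qed
\end{lemma}

\section{Products of conjugates in free groups}\label{sec:free}

Let $F$ be the free group on $p_0,\dots,p_\ell$ and on further generators $t,s_1,\dots,s_\kappa$, which we call \emph{neutral}.
Put $\Lambda=\langle t,s_1,\dots,s_\kappa\rangle$, and write $x(g)=gxg^{-1}$ for $g\in\Lambda$.
The normal closure of the $p_i$ is free on the letters $p_i(g)$.
We prove the following precise form of Theorem~\ref{free}.

\begin{proposition}\label{word}
From $\mathcal T$ one can construct $\ell$, $\kappa$ and a word $w$ in the letters $p_i(g)^{\pm1}$ such that\textup{:}
\begin{enumerate}
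\item $1\in\{w,p_0,\dots,p_\ell\}^+$ in $F$ if and only if $\mathcal T$ halts\textup{;}
\item no homomorphism from $F$ to a bi-ordered group sends $w$ and all the $p_i$ to positive elements\textup{;}
\item $p_0$ occurs just once in $w$, with exponent $-1$, and some letter $p_i(g)$ has positive exponent sum in $w$.
\end{enumerate}
\end{proposition}

\subsection{Rewriting rules}

We use the standard simulation of $\mathcal T$ by a cellular automaton.
It gives a finite set $\mathcal A$, distinct elements $\alpha,\omega,f\in\mathcal A$, and an operation $*\colon\mathcal A^2\to\mathcal A-\{\alpha,\omega\}$ with the following property.
Define rows $c(k,0),\dots,c(k,k+1)$, for $k\ge0$, by
\[
c(k,0)=\alpha,\quad c(k,k+1)=\omega,\quad c(k+1,i)=c(k,i-1)*c(k,i)\quad(1\le i\le k+1).
\]
Then $f$ occurs in some row if and only if $\mathcal T$ halts.

Explicitly, the content of a cell is a tape symbol, possibly together with a state, and all contents with a halting state are identified with $f$.
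Let $\mathcal A$ consist of $\alpha$, $\omega$, the contents, and the pairs of contents.
Let $\alpha*\omega$ be the initial content of the scanned cell, let $a*b=(a,b)$, and let $(a,b)*(b,c)$ be the next content of the middle cell of $abc$.
When combined with contents or pairs, $\alpha$ and $\omega$ act as blanks.
Then row $2k+1$ displays the configuration at time $k$.
The remaining products are never used in the rows.
We set $\omega*\alpha=f$ and choose the others arbitrarily.

Our rewriting system has two \emph{stages} $e\in\Z/2$.
For every $n\in\Z$ there are letters $\s E^0_n$ and $\s E^1_n$.
In addition each stage has its own letters $c_n,c'_n$ $(c\in\mathcal A)$ and $\s L_n,\s R_n,\s K_n,\s B_n,\s Q_n,\s D_n$.
A subscript on a word applies to all its letters.
With $\s S=\alpha'\alpha\omega'\omega\s L\s L$, the rules of stage $e$ are the following, for all $n\in\Z$ and $a,b,c\in\mathcal A$.
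\begin{itemize}
\item[(R1)] $\s E^e_n\to((\s Q\s S)^3\s D)_n$.
\item[(R2)] $u_n\to v_{n+1}$, where $u\to v$ is one of
\[
ab'\to(a*b)'(a*b),\qquad \alpha'\to\alpha'\alpha,\qquad \omega\to\omega'\omega\s L,\qquad \s L\to\s L.
\]
\item[(R3)] $u_n\to v_{n+1}$, where $u\to v$ is one of $c'c\to\s R$, \ $f'f\to\s K$, \ $\s L\to\s B$.
\item[(R4)] $u_{n+1}\to v_n$, where $u\to v$ is one of
\[
\s{RRB}\to\s R,\quad \s{RKB}\to\s K,\quad \s{KRB}\to\s K,\quad \s R\to\s R,\quad \s K\to\s K,\quad \s B\to\s B.
\]
\item[(R5)] $((\s{QKB})^3\s D)_n\to\s E^{e+1}_n$.
\end{itemize}
Each side of a rule has between $1$ and $22$ letters, and no letter occurs on both sides.

\begin{lemma}\label{cycle}
If $\mathcal T$ halts, then a non-empty sequence of rules rewrites $\s E^0_0$ to itself.
If we are also allowed to permute letters, such a sequence exists for every $\mathcal T$.
\end{lemma}

\begin{proof}
By (R1) and (R5), it suffices to rewrite $\s S_0$ to $(\s{KB})_0$ in each stage.
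The rules (R2) take $\s S_0$ successively to the words
\[
\big(c(k,0)'c(k,0)\cdots c(k,k+1)'c(k,k+1)\,\s L^{k+2}\big)_k .
\]
If row $k$ contains $f$, then (R3) gives $(\s R^i\s K\s R^j\s B^{k+2})_{k+1}$ with $i+j=k+1$.
A round of (R4) lowers all subscripts by one and removes one $\s R$ and one $\s B$.
After $k+1$ rounds we reach $(\s{KB})_0$.

For the second assertion, permute $\s S_0$ to $(\omega\alpha'\alpha\omega'\s{LL})_0$.
Since $\omega*\alpha=f$, this rewrites to $(\s{KRBB})_2$, and then to $(\s{KB})_0$.
\end{proof}

\subsection{Homeomorphisms of the line}

For each letter $a$, introduce $22$ new symbols $a[1],\dots,a[22]$, called \emph{slots}, and put
\[
\hat a=a[1]^{-1}\cdots a[8]^{-1}a[9]\cdots a[22].
\]
A \emph{model} assigns to each slot an increasing homeomorphism $g\ge\mathrm{id}$ of $\R$.
Words are composed with the leftmost factor acting first.
A \emph{value} of $a$ is obtained from $\hat a$ by replacing each slot with an arbitrary positive power of its homeomorphism.
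A value of a word is a product of independently chosen values of its letters.
We need to allow these powers because, in the word $w$, each slot will be repeated several times.

\begin{lemma}\label{slots}
Let $I_j$ $(j\in\Z)$ be a locally finite family of disjoint compact intervals, possibly points, in increasing order, and put $x_j=\min I_j$.
Let $(y_j)$ be non-decreasing with $x_{j-7}\le y_j\le x_{j+7}$, and let $\varepsilon>0$.
Then the slots of $a$ can be modeled so that every value of $a$ maps each $I_j$ into $(y_j-\varepsilon,y_j+\varepsilon)$.
If the $I_j$ are points and $y_j=x_{j+7}$ \textup{(}respectively $y_j=x_{j-7}$\textup{)}, then the first $8$ \textup{(}respectively last $14$\textup{)} slots may be the identity.
\end{lemma}

\begin{proof}
Let $(J_j)$ be any such family of intervals, and pick a point in each gap $[\max J_j,\min J_{j+1}]$.
Choose open intervals $(a_j,b_j)\supset J_j$ with disjoint closures and with $b_j$ close to that point.
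Take $g\ge\mathrm{id}$, supported on these intervals, which pushes $J_j$ into a very short interval $J'_j=[b'_j,b_j]$.
Every positive power of $g$ also maps $J_j$ into $J'_j$, and the $J'_j$ are disjoint.

Thus, if the $J_j$ are uniformly close to the points of a non-decreasing sequence $(t_j)$, then one slot moves them close to any $(t'_j)$ with $t_j\le t'_j\le t_{j+1}$.
The additional error is as small as we wish.
Symmetrically, an inverted slot realizes any move with $t_{j-1}\le t'_j\le t_j$.

Use the first slot to push $I_j$ close to $x_j$, and the next seven to move it to $x_{j-7}$.
Use the last fourteen to move it through the points $\min(y_j,x_{j-7+r})$, $r=1,\dots,14$.
In the two special cases, seven moves in one direction suffice.
\end{proof}

Taking $x_j=j|d|/7$, we can model a letter by an \emph{approximate translation} by any $d\neq0$.
This means that all its values $h$ satisfy $|h(x)-x-d|\le|d|/6$, and that the slots acting in the direction opposite to $d$ are the identity.

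\begin{lemma}\label{model}
Assume that $\mathcal T$ does not halt.
Given finitely many rules, and one of them $u^0\to v^0$, there is a model such that\textup{:}
\begin{enumerate}
\item for each given rule $u\to v$, every value of $u$ is pointwise strictly less than every value of $v$\textup{;}
\item every slot which has exponent $-1$ in $(\hat u^0)^{-1}\hat v^0$ is the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\nu\ge2$ so that all subscripts involved lie in $(-\nu,\nu)$.
In stage $e$, give ranks to the letters as follows:
\[
\begin{array}{c|c|c|c|c}
\s E^e_n&\s Q_n,\s D_n&c_n,c'_n,\s L_n&\s R_n,\s K_n,\s B_n&\s E^{e+1}_n\\ \hline
0&1&\nu+n&3\nu-n&4\nu
\end{array}
\]
In each rule, every rank on the right exceeds every rank on the left.
By symmetry, assume that $u^0\to v^0$ belongs to stage $0$.

\medskip\noindent
\textbf{Stage 0}.
Let $r_0$ be the largest rank in $u^0$.
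Model a letter of rank $r$, including the letters $\s E^0_n$ and $\s E^1_n$, by an approximate translation by
\[
-\delta\,100^{r_0-r}\quad(r\le r_0),\qquad \delta\,100^{r-r_0}\quad(r>r_0).
\]
Here $\delta>0$ is so small that no value of a letter moves a point by more than $1$.
Then (2) holds.

Consider a rule of this stage.
If all ranks on its right side exceed $r_0$, then any one letter there moves points further up than the whole left side does.
Otherwise all ranks on the left side are less than $r_0$, and any one letter there moves points further down than the whole right side does.
In both cases we use $22\cdot\frac76<100\cdot\frac56$.
This gives (1) for stage $0$.

\medskip\noindent
\textbf{Stage 1}.
Put $b_o=(2\nu+1)o$ and $\Pi=2\nu(2\nu+1)$.
For $|n|<\nu$, let
\[
Y(c,n)=\{\,b_o+1+i\mid -\nu<o\le n,\ c(n-o,i)=c\,\}+\Pi\Z .
\]
These sets record, at time $n$, a computation started at each time $o\le n$.
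Different copies of rows are separated by gaps, and $Y(f,n)=\varnothing$.

Think of $2i+1$ as a live marker at site $i$, and of $2i$ as a dead one.
The \emph{test} of $Y\subset\Z$ sends $2i+1$ to $2i$ for $i\notin Y$, and fixes all other integers.
We attach non-decreasing maps $\Z\to\Z$ to the letters:
\begin{itemize}
\item $c_n$ is the test of $Y(c,n)$, and $c'_n$ adds $2$ and then makes this test;
\item $\s R_n$ adds $2$, and $\s K_n$ adds $2$ and then makes the test of $\varnothing$;
\item $\s L_n$ and $\s B_n$ subtract $2$;
\item $\s Q_n$ sends $j$ to the least element of $2b_n+1+2\Pi\Z$ greater than $j$.
\end{itemize}
Write $[u]$ for the map attached to a word $u$.
For a rule $u\to v$ in (R2)--(R4), both sides shift the site by the same amount, and dead markers stay dead.
By the definition of the sets $Y(c,n)$, a marker which survives $u$ also survives $v$.
Hence $[u]\le[v]$.
Moreover, $[\s S_n]$ fixes each point of $2b_n+1+2\Pi\Z$, while $[(\s{KB})_n]$ lowers it by one.
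Therefore
\begin{equation}\label{gap}
[(\s{QS})^3_n](j)\ge j+4\Pi+1,\qquad [(\s{QKB})^3_n](j)\le j+2\Pi-1 .
\end{equation}

Put $\varepsilon=1/(60\nu)$.
For one of these letters $a$, of rank $r$, put $\eta=r/(20\nu)$ and apply Lemma~\ref{slots} to
\[
I_j=[\,j-\tfrac12-\eta+\varepsilon,\ j+\tfrac12-\eta-\varepsilon\,],\qquad y_j=[a](j)+\eta .
\]
For $a=\s Q_n$, we first replace the $I_j$ with a common $y_j$ by their convex hull.

Let $0\le\theta\le\frac14$, and let $h$ be a value of a non-empty word $u$ in these letters.
Induction on the length of $u$ gives
\begin{align*}
x\le j+\tfrac12-\theta\ &\Longrightarrow\ h(x)<[u](j)+\theta&&\text{if $\eta+\varepsilon\le\theta$ for all letters of $u$,}\\
x\ge j-\tfrac12-\theta\ &\Longrightarrow\ h(x)>[u](j)+\theta&&\text{if $\eta-\varepsilon\ge\theta$ for all letters of $u$.}
\end{align*}
For a rule in (R2)--(R4), choose $\theta$ so that the first line applies to its left side and the second line to its right side.
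Given $x$, choose $j$ satisfying both hypotheses.
This proves (1) for these rules.

Finally, model $\s D_n$ by an approximate translation by $-3\Pi$.
Use \eqref{gap}, with $\theta=0$ and $\theta=\frac14$ respectively.
Every value of the right side of (R1) sends $x$ above $x+\Pi/2$, and every value of the left side of (R5) sends $x$ below $x+1-\Pi/2$.
The letters $\s E^e_n$ move points by at most $1$, so (1) holds for these rules too.
\end{proof}

\subsection{A single word}

Let $r_{\mu,n}$ $(1\le\mu\le\kappa,\ n\in\Z)$ be the words $\hat u^{-1}\hat v$ of all the rules $u\to v$, where $n$ is the parameter in (R1)--(R5).
Let $\ell$ be the largest number of slots with exponent $+1$ in one of these words.
For each $\mu$, divide $1,\dots,\ell$ into consecutive non-empty intervals, one for each such place in $r_{\mu,0}$, in order.
If $i$ lies in the interval of a place, and $b$ is the slot at that place in $r_{\mu,n}$, we say that the letter $p_i(t^ns_\mu)$ \emph{belongs to} $b$.
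Let $\Psi(b)$ be the product of the finitely many letters belonging to $b$, in the lexicographic order of $(\mu,n,i)$.
Then $\Psi(r_{\mu,n})=t^n\Psi(r_{\mu,0})t^{-n}$.

In $\Psi(r_{\mu,0})$, shorten each positive factor $\Psi(b)$ to the letters $p_i(s_\mu)$ with $i$ in the interval of that place.
Call the result $w_\mu$.
Then $s_\mu^{-1}w_\mu s_\mu$ is the word $p_1\cdots p_\ell$ with inverse letters inserted in its $\ell+1$ gaps.

We define $w$ as follows.
In each gap of $p_1\cdots p_\ell$, insert the inverse letters which these $\kappa$ words have there, one word after another.
Then square each inserted letter, and append $p_0^{-1}$.
With respect to $\{p_0,\dots,p_\ell\}$, we have
\begin{equation}\label{below}
w(t^ns_\mu)\preceq\Psi(r_{\mu,n}).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{word}]
Consider the graph whose vertices are the elements of $\Lambda$ and the cosets $\gamma\langle t\rangle$, where $g$ is joined to each $gs_\mu^{-1}\langle t\rangle$.
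It is a tree, because $\Lambda$ is free on $t$ and the $s_\mu$.
The inverse letters of $w(g)$ which come from $w_\mu$ have the form $p_i(g')^{-1}$, with $g'$ adjacent to $gs_\mu^{-1}\langle t\rangle$.
Moreover $g'\ne g$, since no slot occurs in $r_{\mu,0}$ with both signs.
In particular, the letter $p_1$ has exponent sum $1$ in $w$, which proves (3).

If $\mathcal T$ halts, then by Lemma~\ref{cycle} a non-empty product of conjugates of the $r_{\mu,n}$ is trivial.
Applying $\Psi$ and \eqref{below}, we get $1\in\{w,p_0,\dots,p_\ell\}^+$.

Conversely, suppose that such a relation holds and that $\mathcal T$ does not halt.
It is a trivial product of conjugates, within the free group on the letters, of some letters and of the words $w(g)$ with $g$ in a finite set $\Omega\subset\Lambda$.
By exponent sums, $\Omega\ne\varnothing$.
Root the tree at an element of $\Lambda-\Omega$, and take an element of $\Omega$ farthest from the root.
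After a translation, its parent is the coset $\langle t\rangle$.
The neighbors $t^ns_\mu$ of this coset correspond to the rules.
Let $g_0$ be the parent of $\langle t\rangle$, and let $\Omega'\neq\varnothing$ be the set of its children in $\Omega$.

Apply Lemma~\ref{model} to the rules of $\Omega'\cup\{g_0\}$, with the rule of $g_0$ as $u^0\to v^0$.
For $g\in\Omega'$ and $i\ge1$, send $p_i(g)$ to the homeomorphism of the slot to which it belongs.
Send all other letters to the identity.
No element of $\Omega'$ has a grandchild in $\Omega$, so we have the following.
\begin{itemize}
\item For $g\in\Omega'$, only the inverse letters of $w(g)$ coming from the rule $u\to v$ of $g$ can survive.
Thus $w(g)$ maps to $\hat u^{-1}\hat v$ with positive powers in the positive places and non-positive powers in the negative places.
Replacing a zero exponent by $-1$ can only lower this map.
By Lemma~\ref{model}(1), it is strictly greater than the identity.
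\item The word $w(g_0)$ maps to the identity, by Lemma~\ref{model}(2).
\item For any other $g\in\Omega$, all letters of $w(g)$ map to the identity.
\end{itemize}
So every factor of the relation maps to a homeomorphism $\ge\mathrm{id}$, and at least one is not the identity.
This contradiction proves (1).

For (2), the second part of Lemma~\ref{cycle} gives a non-empty list of words $\Psi(r_{\mu,n})$ in which every letter occurs as often as its inverse.
The corresponding list of words $w(t^ns_\mu)$ contains at most the same positive letters, and at least twice the inverse letters.
Hence every letter occurring in the latter list has negative total exponent.

Suppose that a homomorphism as in (2) exists.
The images of these letters generate a non-trivial finitely generated bi-ordered group.
By H\"older's theorem (see \cite{CR}), this group has a non-zero non-decreasing homomorphism to $\R$.
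It is non-negative on every letter and positive on some letter, so its sum over the list is negative.
But it is non-negative on each $w(t^ns_\mu)$, a contradiction.
\end{proof}

\section{A toroidal $3$--manifold associated to the word}\label{sec:braid}

From now on, $F$ and $w$ are as in Proposition~\ref{word}, and we spell $w^{-1}$ in the generators of $F$.

\subsection{A closed braid}

The exterior $E$ of a closed braid together with its axis is a bundle over the circle, whose fiber $\Delta_E$ is a disk with holes.
We put the base point on the outer boundary, in front of the strands, and let $\tau$ be the loop which it traces.
We use the usual Wirtinger rules.
A strand with meridian $x$ which passes to the right under a strand with meridian $y$ \emph{reads} $y$, and its meridian becomes $x^y$.
Passing to the left, it reads $y^{-1}$, and its meridian becomes $x^{y^{-1}}$.
At the end of the braid every strand reads $\tau$, and its meridian, conjugated by $\tau$, is the initial meridian in that position.

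The longitude of a component is the product of the elements which it reads.
The axis has meridian $\tau$, and its longitude is the product of the initial meridians of all strands.
In the generator $\sigma_i$, the $i$-th strand passes under the next one.

For each generator $y$ of $F$ we take a \emph{block} of strands, and we place the blocks side by side.
From left to right, the block of $y$ consists of
\begin{itemize}
\item three \emph{fixed} strands, the third of which is the \emph{main} strand;
\item the \emph{minus bundle}, with one strand for each occurrence of $y^{-1}$ in $w^{-1}$;
\item the \emph{plus bundle}, with one strand for each occurrence of $y$ in $w^{-1}$.
\end{itemize}
The strands of the bundles are called \emph{moving}.

Our braid has two halves.
In the first half, the moving strands go to the far right under the fixed strands, keeping their order.
There they undergo a positive permutation braid, and then they return under the fixed strands.
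In the second half, each block undergoes the braid
\begin{equation}\label{block}
\sigma_3^{-2}\,\sigma_2^2\,\sigma_3^2\cdot\sigma_4\cdot\sigma_3^{-2}\,\sigma_1\sigma_2^2\sigma_1\,\sigma_3^2 ,
\end{equation}
where each bundle is a flat band and counts as one strand.
For $y=p_i$, we omit the second factor $\sigma_3^{-2}$.
We choose the permutation so that the strand of each letter of $w^{-1}$ continues as the strand of the cyclically next letter.

The moving strands then form a single component $L_0$.
Let $L_1,\dots,L_k$ be the fixed strands and the axis.
Denote by $m_j$ and $\lambda_j$ the meridian and longitude of $L_j$, and by $T_j$ both its boundary torus and the group of that torus.
Put $G=\pi_1(E)$.

For later use we choose a star $\Theta_E$ in the fiber just after the first factor $\sigma_3^{-2}$ of all the blocks.
Its center lies behind the strands.
Its legs run, from behind, to the outer boundary, to each fixed strand, and to the strand of the plus bundle of $p_0$.
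So exactly one leg ends on each $T_j$.
Let $E^\circ$ be the exterior of $\Theta_E$ in $E$, and let $T_j^\circ=T_j\cap E^\circ$.

The Wirtinger rules are given by homotopies in front of the strands, so they remain valid in $E^\circ$.
The only change is that the meridian of a strand may be replaced by a conjugate where a leg meets it.

\begin{lemma}\label{longitudes}
In $\pi_1(E^\circ)$, with respect to the set of meridians $\{m_0,\dots,m_k\}$, we have\textup{:}
\begin{enumerate}
\item $\lambda_j\in\{m_0,\dots,m_k\}^+$ for $j\ge1$\textup{;}
\item there is a homomorphism $\iota\colon F\to\pi_1(E^\circ)$ such that each $\iota(p_i)$ is conjugate to a meridian and $\lambda_0\succeq\iota(w)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among $L_1,\dots,L_k$, only the main strands read inverses of meridians.
In $\sigma_3^{-2}$, a main strand reads $u^{-1}$, where $u$ is the product of the meridians of a bundle.
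In the following $\sigma_3^2$ it reads the same $u$, and in between it reads only meridians.
This proves (1).

Let $q_1,q_2,q_3$ be the meridians of the main strand of $y$ at the start, at the factor $\sigma_4$, and at the end.
Then $q_3\tau=\tau q_1$.
During the second half and the closing, a strand of the minus bundle reads an element $\succeq q_1^{-1}q_2$.
A strand of the plus bundle reads
\[
q_2^{-1}q_3\tau\succeq q_2^{-1}q_1\quad(y\text{ neutral}),\qquad q_3\tau\succeq q_1\quad(y=p_i).
\]
Let $g_y$ be the product of the initial meridians of the fixed strands to the right of this block.
A moving strand reads $g_y^{-1}$ when it comes to the block from the far right, and $g_y$ when it goes back.
In the permutation braid it reads only meridians.
So (2) holds with $\iota(y)=(q_2^{-1}q_1)^{g_y}$ for neutral $y$, and $\iota(y)=q_1^{\,g_y}$ for $y=p_i$.
\end{proof}

We also need a homomorphism in the opposite direction.
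Define $\rho\colon G\to F*\langle z\rangle$ by killing $\tau$ and the moving meridians, and by sending the initial meridians of the fixed strands of the block of $y$ to
\[
z^{-1},\quad zy^{-1},\quad y .
\]
This is well defined.
Indeed, these three strands undergo the full twist $\sigma_2^2\sigma_1\sigma_2^2\sigma_1$, which conjugates each meridian by the product of the three, and this product maps to $1$.

We have $\rho(g_y)=1$, $\rho(q_1)=\rho(q_3)=y$ and $\rho(q_2)=y^z$.
Hence $\tilde w=\rho(\lambda_0)^{-1}$ lies in $F*F^z$, and the retraction onto $F$ sends $\tilde w$ to $w$.

\begin{lemma}\label{tilde}
If $\mathcal T$ does not halt, then $1\notin\{\tilde w,p_0,\dots,p_\ell\}^+$ in $F*\langle z\rangle$.
\end{lemma}

\begin{proof}
The normal closure of $F$ is the free product of the groups $F^{z^n}$.
A relation would be a trivial product of conjugates, within this free product, of elements $\tilde w^{z^n}$ and $p_i^{z^n}$.
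Some $\tilde w^{z^n}$ must occur, and we may assume that the least such $n$ is $0$.
Retracting onto $F$, we contradict Proposition~\ref{word}(1).
\end{proof}

\begin{lemma}\label{BO}
The group $G$ is bi-orderable.
\end{lemma}

\begin{proof}
Let $K$ be the normal closure of $m_0$, and put $\Gamma=G/K$.
Then $\Gamma=F'\rtimes\Z$, where $F'$ is free on the meridians of the fixed strands.
These strands form a pure braid, so $\Z$ acts trivially on $H_1(F')$.
Thus $\Gamma$ is bi-orderable by Lemma~\ref{magnus}; compare \cite{KR}.

The group $K$ is free on the $F'$--conjugates of the initial moving meridians.
Since the braid permutes the conjugacy classes of these meridians cyclically, $\Gamma$ permutes the corresponding basis of $H_1(K)$ transitively.
The stabilizer of $[m_0]$ meets $F'$ trivially, and its degrees in $\Z$ are multiples of the number of moving strands.
So it is generated by the image $\lambda$ of $\lambda_0$, and $H_1(K)=\Z[\Gamma/\langle\lambda\rangle]$.

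Let $C$ be the centralizer of $\lambda$.
The set $\Gamma/C$ has an invariant order, being the conjugacy class of $\lambda$.
By Proposition~\ref{word}(3), the linking number with the main strand of $p_0$ is a homomorphism $\Gamma\to\Z$ which sends $\lambda$ to $1$.
So $\langle\lambda\rangle$ is a direct factor of $C$, and $C/\langle\lambda\rangle$ is bi-orderable.
The lexicographic order on $\Gamma/\langle\lambda\rangle$ is invariant, and Lemma~\ref{magnus} applies.
\end{proof}

\subsection{Attaching a Seifert fibered piece}

Let $\Delta_B$ be a sphere with $k+1$ holes, and let $B=\Delta_B\times S^1$, with Seifert fiber $m$.
Glue $B$ to $E$ so that each $m_j$ is identified with $m$, and the $\lambda_j$ with the oriented boundary components of $\Delta_B$.
All the pairs $(m_j,\lambda_j)$ orient $\partial E$ in the same way, so we obtain a closed orientable manifold $Z=E\cup B$.

Let $J$ be the set of indices of the fixed strands, other than the main strands of $p_0,\dots,p_\ell$.
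Choose $\phi\colon G\to\R$ so that the $\phi(m_j)$ with $j\in J$ are positive and rationally independent, and $\phi(m_j)=0$ for $j\notin J$.

The three fixed strands of a block link each other once, and the axis links each of them once.
The component $L_0$ has linking number zero with $L_j$ for $j\in J$.
Hence $\phi(\lambda_0)=0$, $\phi(\lambda_j)>0$ for $j\ge1$, and $\phi$ is injective on $T_j$ for $j\in J$.
We order each $T_j$ totally, with positive cone
\[
C_j=\begin{cases}
\{x\in T_j\mid\phi(x)>0\}&(j\in J),\\
\{\lambda_j^am_j^b\mid a>0,\text{ or }a=0<b\}&(j\notin J,\ j\ne0),\\
\{\lambda_0^am_0^b\mid a<0,\text{ or }a=0<b\}&(j=0).
\end{cases}
\]
Let $\operatorname{lk}\colon G\to\Z$ send every meridian to $1$.
Let $P$ be the set of $g\in G$ satisfying one of the following.
\begin{itemize}
\item[(i)] $\phi(g)>0$.
\item[(ii)] $\phi(g)=0$ and $\rho(g)\in\{\tilde w,p_0,\dots,p_\ell\}^+$.
\item[(iii)] $\phi(g)=0$, $\rho(g)=1$ and $\operatorname{lk}(g)>0$.
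\end{itemize}
This is a conjugation invariant subsemigroup containing every $C_j$.
If $\mathcal T$ does not halt, then $1\notin P$ by Lemma~\ref{tilde}.

\begin{lemma}\label{cones}
\begin{enumerate}
\item There is a bi-ordering of $\pi_1(B)$ in which all the $C_j$ are positive.
\item For any choice of base paths for the tori, there is a left-ordering of $G$ in which all the $C_j$ are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The classes $m,\lambda_1,\dots,\lambda_k$ form a basis of $H_1(B)$, and $\lambda_0=-\sum_{j\ge1}\lambda_j$.
Let $\psi_1$ be $1$ on the $\lambda_j$ with $j\notin J\cup\{0\}$, and $0$ on the rest of the basis.
Choose $\psi_2$ with $\psi_2(m)=1$ and $\psi_2(\lambda_j)=\phi(\lambda_j)/\phi(m_j)$ for $j\in J$.
Order first by $\psi_1$, then by $\psi_2$, and then by any bi-ordering.

(2) The base path of $T_0$ determines a conjugate $w'$ of $\tilde w$.
The normal closure of the $p_i$ in $F*\langle z\rangle$ is free on their conjugates by $\Lambda*\langle z\rangle$.
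By Proposition~\ref{word}(3), one of these generators has positive exponent sum in $w'$.
Giving it a large weight, we find a homomorphism to $\R$ which is positive on $w'$ and on all these generators.
Since subgroups of free groups and the quotient $\Lambda*\langle z\rangle$ are left-orderable, $F*\langle z\rangle$ has a left-ordering in which $w'$ and all conjugates of the $p_i$ are positive.
Now order $G$ by $\phi$, then by $\rho$, then by $\operatorname{lk}$, and then by Lemma~\ref{BO}.
\end{proof}

\begin{proposition}\label{toroidal}
If $\mathcal T$ does not halt, then no element of $G$ or of $\pi_1(B)$ is a generalized torsion element of $\pi_1(Z)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{sink} to $P$ and the positive cone of Lemma~\ref{cones}(1).
It excludes all elements of $\pi_1(B)$ and of $P\cup P^{-1}$.
Suppose that $g\in G$ is a generalized torsion element of $\pi_1(Z)$, and form $\{g\}^+$ in $G$.

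\medskip\noindent
\textbf{Case 1}. $\{g\}^+$ contains $m_j^d$ for some $j$ and $d\ne0$.

Inverting $g$, we may assume $d>0$.
Then $[g]$ is a positive multiple of $[m_j]$ in $H_1(E)$.
If $j\in J$, then $g$ satisfies (i).
If $L_j$ is the axis or $L_0$, then $1\in\{\rho(g)\}^+$ in a free group.
So $\rho(g)=1$, and $g$ satisfies (iii).

If $L_j$ is the main strand of $p_i$, then $p_i^d$ lies in the normal closure of $\rho(g)$.
By the Freiheitssatz \cite{MKS}, a non-trivial consequence of a cyclically reduced word involves every generator of that word.
Hence $\rho(g)$ is conjugate to a power of $p_i$.
This power is positive by exponent sums, so $g$ satisfies (ii).
In all cases $g\in P$, a contradiction.

\medskip\noindent
\textbf{Case 2}. $\{g\}^+$ contains no such element.

Take a reduced surface for $g$, and root its tree at a part in $E$.
By Lemma~\ref{BO}, there is a part in $B$.
Let $S'$ be one farthest from the root.
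Its children are leaves.
So the circles between $S'$ and its children, oriented coherently, lie in $\{g\}^+$.
They are homologous in $E$ to positive multiples of $[g]$.

Each $H_1(T_j)$ injects into $H_1(E)$.
Hence $[g]\ne0$, and those circles which lie on the same torus $T_j$ have non-zero $\lambda_j$--coefficients of the same sign.
The tori of the first strands of three different blocks have images in $H_1(E;\Q)$ which pairwise meet in $0$.
So at least two tori contain none of these circles, and at least one torus is missed by all of $\partial S'$.

It follows that $m$ and the $\lambda_j$ of the tori met by $\partial S'$ are independent in $H_1(B)$.
Since $\partial S'$ is null-homologous in $B$, it must lie entirely on the torus of the parent circle, and be null-homologous there.
We can therefore map $S'$ into that torus and push it into $E$.
This reduces the number of circles, a contradiction.
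\end{proof}

\section{Generalized torsion elements in hyperbolic $3$--manifold groups}\label{sec:hyp}

Choose a star $\Theta_B\subset\Delta_B\times\{\mathrm{pt}\}$ with one leg to each boundary circle.
Its exterior in $\Delta_B$ is a disk which meets each boundary circle in one interval.
We arrange that the ends of $\Theta_B$ match those of $\Theta_E$.
Let $W$ be the exterior of the graph $\Theta_E\cup\Theta_B$ in $Z$, and \emph{let $M$ be the double of $W$}.
Folding gives a map $M\to W\subset Z$.

\subsection{The two pieces of the double}

Let $X$ be $E$ or $B$, with fiber $\Delta$ and star $\Theta$.
Let $H=\pi_1(X)$, based at the center of $\Theta$, and use the legs as base paths for the $T_j$.
Let $X^\circ$ be the exterior of $\Theta$.
Its frontier $\Phi$ in $X$ is a sphere with $k+1$ holes.
Put $V=H_1(\Phi)$.
It is generated by the classes $e_j=[\partial T_j^\circ]$, with the single relation $\sum e_j=0$.

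Let $\hat X$ be the double of $X^\circ$ along $\Phi$.
Then $M=\hat E\cup\hat B$, and the walls are the doubles $\hat T_j$ of the $T_j^\circ$.
We also write $\hat T_j$ for the group of this surface.
Folding gives surjections $\pi_1(\hat X)\to H$ and $\hat T_j\to T_j$, denoted by $a\mapsto\bar a$.
Let $K_X$ and $K_j$ be their kernels.

\begin{lemma}\label{kernel}
The manifold $\hat X$ is aspherical, and $K_X$ and $K_j$ are free.
There are compatible equivariant embeddings
\[
H_1(K_X)\subset\Z[H]\otimes(V\oplus\Z e_*),\qquad H_1(K_j)\subset\Z[T_j]\otimes(\Z e_j\oplus\Z e_*),
\]
where $e_*$ is a new basis vector, and the $e_*$--coefficients of each class have sum zero.
The second embedding does not depend on $X$.
In particular, the walls are $\pi_1$-injective.
\end{lemma}

\begin{proof}
In the universal cover $\tilde\Delta\times\R$ of $X$, we may assume that the stars $\gamma\Theta$ $(\gamma\in H)$ lie in the integer levels.
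Let $\tilde X^\circ$ be their exterior.
The integer levels cut it into contractible slabs, along contractible regions.
So $\tilde X^\circ$ is homotopy equivalent to a graph, with a vertex for each slab and an edge for each region.
The frontier $\gamma\Phi$ corresponds to the subgraph formed by the $k+1$ regions adjacent to $\gamma\Theta$.

In each level, the incidence graph of stars and regions is a tree.
Hence $\pi_1(\tilde X^\circ)$ is the free product of the groups $\pi_1(\gamma\Phi)$, suitably based.
So, relative to its frontier, $\tilde X^\circ$ is homotopy equivalent to the union of the $\gamma\Phi$, each joined by an arc to one common point.
Its double, which is the cover of $\hat X$ with group $K_X$, is then equivalent to the union of the $\gamma\Phi$, each joined to two common points.
This has the homotopy type of a graph.

A first homology class of the double is determined by its folded image in $\bigoplus_\gamma H_1(\gamma\Phi)$ and by its intersection numbers with the $\gamma\Phi$.
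These numbers have sum zero, and we take them as the $e_*$--coefficients.
The same description applies to the cover of $\hat T_j$, which is the double of a plane with holes.
Finally, $K_j\to K_X$ is injective by naturality of leading terms.
\end{proof}

\begin{lemma}\label{agree}
The groups $K_E$ and $K_B$ have bi-orderings, invariant under $\pi_1(\hat E)$ and $\pi_1(\hat B)$ respectively, which agree on every $K_j$.
The groups $\pi_1(\hat E)$ and $\pi_1(\hat B)$ are bi-orderable.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{magnus} to $\Sigma=H\times\{e_1,\dots,e_k,e_*\}$, ordered lexicographically by means of Lemma~\ref{cones}.
The leading term of an element of $K_j$ involves only elements of $T_j$, and there the orderings from $E$ and $B$ agree.
\end{proof}

Let $A_j\subset\pi_1(\hat X)$ be the preimage of $T_j$.

\begin{lemma}\label{retract}
There is a retraction $r\colon A_j\to\hat T_j$.
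\end{lemma}

\begin{proof}
Let $X_j$ be the cover of $X$ with group $T_j$.
It is a bundle over a circle, and each fiber deformation retracts to its circle of intersection with the compact torus $T_j\subset\partial X_j$.
Exactly one lifted star has a leg ending on this torus, say at $x$.
This leg and any other leg of that star form a proper arc $\beta$ in a fiber.
There is a retraction of that fiber onto its circle for which $\beta$ is the preimage of $x$.
Extend it to a fiber-preserving retraction $X_j\to T_j$.

Removing the stars, and deforming $T_j-\{x\}$ to $T_j^\circ$, we obtain a retraction $X_j^\circ\to T_j^\circ$.
The neighborhood of the special star, with $\beta$ removed, has cyclic group generated by $\partial T_j^\circ$.
The neighborhoods of the other stars are balls missing $\beta$.
So, after a homotopy fixed on $T_j^\circ$, all frontiers map into $\partial T_j^\circ$.
The double of this map induces $r$.
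\end{proof}

We will use the following fact about $X$.
The peripheral subgroups of $H$ are the stabilizers of the boundary lines of $\tilde\Delta$, and a non-trivial element of $\pi_1(\Delta)$ preserves at most one such line.
In particular, $T_j$ is its own centralizer.

\begin{lemma}\label{RTF}
The subgroup $\hat T_j$ is relatively torsion-free in $\pi_1(\hat X)$.
\end{lemma}

\begin{proof}
Suppose $ac_1\cdots ac_n=1$ with $c_i\in\hat T_j$.
If $\bar a\notin T_j$, then in a bi-ordering of $H$ we have $\bar ax\bar a^{-1}>x$ for some $x\in T_j$.
Conjugation by each $\bar a\bar c_i$ preserves the order and raises $x$.
So does their composition, which is absurd.

Hence $a\in A_j$.
Write $a=a'\,r(a)$, so that $r(a')=1$.
Applying $r$ to the relation, we see that it reduces to $1\in\{a'\}^+$.
By Lemma~\ref{agree}, $a'=1$.
\end{proof}

\subsection{Hyperbolicity}

\begin{proposition}\label{hyperbolic}
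The manifold $M$ is hyperbolic.
\end{proposition}

\begin{proof}
By Lemma~\ref{kernel}, the closed orientable manifold $M$ is aspherical.
By the Geometrization Theorem (see \cite{AFW1}), it suffices to show that $\pi_1(M)$ contains no $\Z^2$.

\begin{claim}\label{noZ2}
The group $\pi_1(\hat X)$ contains no subgroup $U\cong\Z^2$.
\end{claim}

\begin{proof}
Since $K_X$ is free, $U$ has an element $a$ with $\bar a\neq1$.
If $1\ne x\in U\cap K_X$, then $\bar a$ fixes $\operatorname{lt}(x)$.
This is impossible, because $H$ is torsion-free and permutes the monomials freely.

So $U$ injects into $H$, and folding gives a torus in $X^\circ$ which is $\pi_1$-injective in $X$.
In the infinite cyclic cover $\Delta\times\R$, it lifts to a cylinder which crosses every level.
Hence one essential loop of $\Delta$ can be homotoped off each of the lifted stars $\Theta_n\subset\Delta\times\{n\}$.

Give $\Delta$ a hyperbolic metric with geodesic boundary.
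The geodesic of this loop misses the geodesic arcs which correspond to the pairs of legs of the $\Theta_n$.
Finitely many of these arcs connect all the boundary circles of $\Delta$.
For $X=E$, this holds because the braid permutes the moving strands cyclically.
Since $\Delta$ is planar, these arcs cut it into disks, a contradiction.
\end{proof}

By the claim, a subgroup $\Z^2$ of $\pi_1(M)$ would act by translations on a line in the Bass--Serre tree of $\hat E\cup\hat B$.
So some $x\ne1$ would fix that line pointwise.
At a vertex of the line, after a conjugation, its two edges are cosets $\hat T_j$ and $a\hat T_i$ in $\pi_1(\hat X)$, and $x\in\hat T_j\cap a\hat T_ia^{-1}$.

\begin{claim}\label{distinct}
If $i=j$, then $\bar a\notin T_j$. If $X=B$, then $i\ne j$.
\end{claim}

\begin{proof}
Suppose $i=j$ and $a\in A_j$.
We may choose $a\neq1$ in its coset with $r(a)=1$.
Then $x^a=r(x^a)=x$, so $\langle a,x\rangle\cong\Z^2$, contrary to Claim~\ref{noZ2}.

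Now suppose $X=B$ and $i=j$.
If $\bar x=1$, then $\operatorname{lt}(x)$ is supported on each of the disjoint cosets $T_j$ and $\bar aT_j$, which is impossible.
Otherwise $\bar x$ lies in two different peripheral subgroups, so it is a non-trivial power of $m$.
Folding gives an annulus in $B^\circ$ with core $\bar x$, whose spanning arcs represent $T_j\bar aT_j$.
The preimage of the fiber containing $\Theta_B$ includes a spanning arc.
This arc lies in the disk complementary to $\Theta_B$, with both ends on the same interval of $\partial\Delta_B$.
Hence $\bar a\in T_j$, a contradiction.
\end{proof}

By Claim~\ref{distinct}, the line has an edge of a type $j$ for which $L_j$ is not the axis.
We may take it to be $\hat T_j$.
Let $a\hat T_i$ and $a'\hat T_{i'}$ be the adjacent edges on the sides of $\hat B$ and $\hat E$, respectively.
Then $i\ne j$, and the subgroup $U_B=T_j\cap\bar aT_i\bar a^{-1}$ lies in $\langle m\rangle$.
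The subgroup $U_E=T_j\cap\bar a'T_{i'}(\bar a')^{-1}$ meets $\langle m\rangle$ trivially, because $m=m_j\in\pi_1(\Delta_E)$ preserves only one boundary line.
Thus $U_B\cap U_E=1$, and $x\in K_j$.

Let $R$ be the subspace of $H_1(K_j;\Q)$ consisting of the classes which lie in $\bar aH_1(K_i;\Q)$ on one side and in $\bar a'H_1(K_{i'};\Q)$ on the other.
Tensor powers commute with intersections of subspaces, so $\operatorname{lt}(x)\in R^{\otimes d}$.
A class in $R$ has no $V$--component, since $e_i$ and $e_j$ are independent.
Its $e_*$--component is supported on the intersection of a coset of $U_B$ with a coset of $U_E$.
This is at most one point, and the coefficients have sum zero.
Hence $R=0$, a contradiction.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
The word, the braid, the gluing and the graph are given explicitly in terms of $\mathcal T$, so a triangulation of $M$ can be computed.
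By Proposition~\ref{hyperbolic}, $M$ is hyperbolic.

In $W$, all the meridians $m_j$ are freely homotopic to the Seifert fiber $m$, because the complement of $\Theta_B$ in $\Delta_B$ is connected.
Also $m\ne1$ in $\pi_1(M)$, since its image in $\pi_1(Z)$ is non-trivial.
By Lemma~\ref{longitudes}(1), $\lambda_j\in\{m\}^+$ for $j\ge1$.
A copy of $\Delta_B$ which misses $\Theta_B$ then shows that $\lambda_0^{-1}\in\{m\}^+$.
By Lemma~\ref{longitudes}(2),
\[
\iota(w),\ \iota(p_0),\ \dots,\ \iota(p_\ell)\in\{m\}^+\qquad\text{in }\pi_1(M).
\]
If $\pi_1(M)$ were bi-ordered, we could assume $m>1$, and this would contradict Proposition~\ref{word}(2).
This proves (2).
If $\mathcal T$ halts, then $1\in\{m\}^+$ by Proposition~\ref{word}(1), so $m$ is a generalized torsion element.

Now assume that $\mathcal T$ does not halt, and suppose that $g$ is a generalized torsion element of $\pi_1(M)$.
By Lemmas~\ref{elliptic} and \ref{RTF}, we may assume $g\in\pi_1(\hat X)$, where $X$ is $E$ or $B$.
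Its image $\bar g$ is trivial by Proposition~\ref{toroidal}, so $g\in K_X$.
Inverting $g$ if necessary, we may assume that it is positive in the ordering of Lemma~\ref{agree}.

A loop in $\hat T_j$ which lies in the normal closure of $g$ is null-homotopic in $Z$, so it lies in $K_j$.
Hence Lemma~\ref{sink} applies to the positive cones of $K_E$ and $K_B$.
It shows that $g$ is not a generalized torsion element, a contradiction.
This proves (1).
\end{proof}

Corollaries~\ref{undecidable} and \ref{conjecture} follow from the undecidability of the halting problem.

\begin{proof}[Proof of Corollary~\ref{orders}]
Suppose that the assertion fails for $f$.
Given a closed hyperbolic $3$--manifold with $n$ tetrahedra, use \cite{DG} to test, for each $d\le f(n)$, whether the system $g^{x_1}\cdots g^{x_d}=1$, $g\ne1$ has a solution in its fundamental group.
This would decide whether there is a generalized torsion element, contradicting Corollary~\ref{undecidable}.
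\end{proof}

\end{document}
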